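\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\co}{\mathbb{C}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ee}{\mathcal{E}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\grp}{\mathcal{G}}
\newcommand{\z}{\bar z}
\newcommand{\rp}{\operatorname{Re}}
\newcommand{\ip}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convergent normal forms for CR singularities]{Convergent normal
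forms for CR singularities of real codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Real analytic CR singularities of real codimension $2$ in $\co^n$,
$n\ge3$, are classified by a convergent normal form for the whole
defining equation, whenever the quadric model has a finite
dimensional isotropy group. This covers every nondegenerate point
that is not quadratically flat, and all but three of Coffman's
non-flat quadratic normal forms in $\co^3$. At nondegenerate flat
points in general position, formal equivalences converge under a
finite type condition. Without that condition, two such fourfolds in
$\co^3$ can be formally but not biholomorphically equivalent.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Near a point where its tangent space is a complex hyperplane, a real
analytic submanifold $M\subseteq\co^n$ of real codimension $2$ is the
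graph of a function vanishing to second order. For fourfolds in
$\co^3$, Coffman (\cite{coffman} Theorem 7.1) classified the quadratic
part of this function under holomorphic coordinate changes. This
article classifies the germ of $M$ itself, in every dimension $n\ge3$.

The main result is a normal form for the terms of all degrees. It is
reached by a convergent transformation, and it is unique up to
finitely many parameters. The only hypothesis is that the quadric
defined by the quadratic part has a finite dimensional isotropy group.
This hypothesis is also necessary and sufficient for the convergence
of all formal equivalences between manifolds with that quadratic part.
In $\co^3$ it holds for all the entries of Coffman's table that are
not quadratically flat, with exactly three exceptions. The
construction occupies Sections \ref{charts} and \ref{nf}, and the
hypothesis is made explicit in Section \ref{quadrics}.

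At a quadratically flat point, convergence depends on the higher order
terms. In Section \ref{flat} we prove it for all nondegenerate points
in general position that have finite type. One might expect formal
equivalence to imply biholomorphic equivalence at every nondegenerate
point when $n\ge3$, but Section \ref{ex} gives a counterexample.
Earlier work is recalled in Subsection \ref{known}, and the theorems
are collected in Section \ref{sum}.

\section{The higher order terms}\label{hot}

\subsection{Defining equations and formal transformations}\label{de}

Let $n\ge3$, and give $\co^n$ the coordinates $Z=(z,w)$, where
$z\in\co^{n-1}$ is a column vector. As in \cite{coffman} \S2, a germ
$M$ with a CR singular point at the origin can be written
\begin{equation}\label{M}
  w=h(z,\z)=q+e_3+e_4+\cdots,\qquad q=\z^TRz+\rp(z^TPz).
\end{equation}
Here $P$ is symmetric, and $e_d$ lies in the space $\pp_d$ of complex
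homogeneous polynomials of degree $d$ in $(z,\z)$. The point is
``nondegenerate'' if $\det R\ne0$. It is ``quadratically flat,'' and
we call $q$ flat, if $R$ is a multiple of a Hermitian matrix; then $q$
can be made real valued. By \cite{coffman} Theorem 4.1, $M$ is in
general position exactly when
$\Gamma=\mat{R}{\bar P}{P}{\bar R}$ is nonsingular.

We replace $\bar Z$ by an independent variable $W=(\zeta,\omega)$. A
bar over a series conjugates its coefficients, and
$h^*(z,\zeta)=\bar h(\zeta,z)$. The complexification of $M$ is
\[
  \mm=\{w=h,\ \omega=h^*\}\subseteq\co^n\times\co^n.
\]
A formal equivalence $M\to M'$ is an invertible formal map $H$ fixing
$0$ such that $(H,\bar H)$ takes $\mm$ to $\mm'$.

Give $z$ weight $1$ and $w$ weight $2$. Let $V_d$ be the space of
pairs $v=(f,g)$ of weighted homogeneous polynomials in $Z$, where $f$
is $\co^{n-1}$-valued of weight $d-1$ and $g$ is scalar of weight $d$.
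For $d\ge3$, the transformation $\id+v$ leaves $q,e_3,\ldots,e_{d-1}$
unchanged, and adds to $e_d$ the polynomial
\begin{equation}\label{L}
  L_dv=g(z,q)-q_z\cdot f(z,q)-q_\zeta\cdot\bar f(\zeta,q^*).
\end{equation}
The map $L_d:V_d\to\pp_d$ is real linear. Its kernel consists of the
vector fields in $V_d$ whose real flows preserve the quadric $w=q$.

Let $G^0$ be the group of weight preserving automorphisms of the
quadric. This is the stabilizer of $(R,P)$ under the action used in
\cite{coffman}. A formal equivalence between two manifolds (\ref{M})
with the same $q$ has a unique factorization
\begin{equation}\label{factor}
  \cdots\circ(\id+v_4)\circ(\id+v_3)\circ H^0,
  \qquad H^0\in G^0,\quad v_d\in V_d.
\end{equation}

\begin{defn}\label{fdi}
  The polynomial $q$ has ``finite dimensional isotropy'' if $L_d$ is
  injective for all large $d$.
\end{defn}

\begin{lem}\label{div}
  If $q$ does not have finite dimensional isotropy, then the quadric
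  $w=q$ has a divergent formal automorphism.
\end{lem}
\begin{proof}
  Choose nonzero $v_d\in\ker L_d$ for infinitely many $d$. The flow of
  $v_d$ at real time $c_d$ is $\id+c_dv_d$ plus terms of higher
  weight. Compose these flows in order of increasing $d$, choosing
  each $c_d$ so that the $V_d$ component of the composite has a
  coefficient of modulus at least $d!$. Later factors do not alter
  that component.
\end{proof}

\subsection{A finite type condition}

\begin{defn}\label{ft}
  $M$ has ``infinite type'' if there is a formal series $g(z)=O(2)$
  such that $h-g$ is the product of a formal unit and a real valued
  formal series. Otherwise $M$ has ``finite type.''
\end{defn}

So infinite type means that the formal complex hypersurface $w=g(z)$
cuts $M$ by one real equation instead of two. Holomorphically flat
manifolds have infinite type. If $q$ is not flat, then $M$ has finite
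type.

\subsection{Previously known cases}\label{known}

For $n=2$, Moser and Webster \cite{mw} found a convergent normal form
at elliptic points with nonzero Bishop invariant. Huang and Yin
\cite{hy2} treated the vanishing Bishop invariant. At hyperbolic
points, formal equivalence does not imply holomorphic equivalence
(\cite{gong}). A recent survey is \cite{gs}.

For $n\ge3$, quadratic normal forms beyond those of \cite{coffman}
were given by Slapar and Star\v{c}i\v{c} \cite{ss} in the flat case.
The results known to us on normal forms of all orders concern special
quadratic parts. For $q=\sum|z_j|^2$, Huang and Yin \cite{hy1} gave a
formal pseudo-normal form, and proved that a manifold formally
equivalent to the quadric is holomorphically equivalent to it. Burcea
\cite{b1} gave a formal normal form for a class of manifolds with this
$q$, and studied the convergence of equivalences in \cite{b2}. Gong
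and Lebl \cite{gl} studied normal forms in the Levi-flat case.

Fang and Huang \cite{fh} considered manifolds whose CR points are
nonminimal. We will use the following result of theirs.

\begin{prop}[\cite{fh} Theorems 1.2 and 3.1]\label{FH}
  Suppose $M$ is nonminimal at all of its CR points near $0$. If
  $\det R\ne0$, then $q$ is flat. If $n=3$, then $q$ is flat or is
  equivalent to one of
  \begin{equation}\label{three}
    \z_1z_2,\qquad \z_1z_2+\rp(z_1^2),\qquad \z_1z_2+2\rp(z_1z_2).
  \end{equation}
\end{prop}

\section{Charts determined by the complexification}\label{charts}

The plan is to attach to $M$ a holomorphic chart on a thin cone with
vertex at the CR singular point. In this Section the two factors of
$\co^n\times\co^n$ are unrelated, and they are transformed by
independent maps $H$ and $\tilde H$.

\subsection{Regular points}

Let $\mm_0=\{\rho(Z,W)=0\}$, where $\rho=(\rho_1,\rho_2)$ is
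holomorphic. The subsets of $\mm_0$ on which $Z$ is constant are its
``$Z$-fibers,'' and similarly for $W$.

\begin{defn}\label{reg}
  A point $(p,\tilde p)\in\mm_0$ is ``regular'' if:
  \begin{itemize}
    \item[(r1)] $\rho_Z$ and $\rho_W$ both have rank $2$ there;
    \item[(r2)] no constant vector $v\ne0$ satisfies $\rho_Zv=0$ along
      the germ of the $Z$-fiber through the point, and likewise with
      $W$ in place of $Z$;
    \item[(r3)] the vector fields tangent to the $Z$-fibers or to the
      $W$-fibers, with their iterated brackets, span the tangent
      space there.
  \end{itemize}
\end{defn}

These are the complexified forms of genericity, finite nondegeneracy,
and minimality. They are open conditions.

A ``deformation'' of an object is a holomorphic family, with
parameters near $0$ in a complex vector space, that reduces to the
object at $0$. Deformations of a germ or jet of a map at $p$ may move
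$p$. The next Lemma adapts the reflection of jets along Segre
varieties, due to Baouendi, Ebenfelt, and Rothschild \cite{ber2}, so
that it produces a chart from a single manifold.

\begin{lem}\label{chart}
  Let $\Omega$ be a product of small balls around a regular point
  $(p,\tilde p)$. There is an integer $k$ with the following property,
  where $\Lambda_0$ is the $k$-jet at $p$ of the identity of $\co^n$.
  To deformations $\mm$ of $\mm_0\cap\Omega$ and $\Lambda$ of
  $\Lambda_0$, one can assign a deformation $\chi(\mm,\Lambda)$ of the
  identity germ at $p$, compatibly with substitution of parameters, so
  that
  \begin{equation}\label{equiv1}
    \chi\big((H,\tilde H)\mm,\,H\circ\Lambda\big)=H\circ\chi(\mm,\Lambda)
  \end{equation}
  for all deformations $(H,\tilde H)$ of the identity of $\Omega$.
\end{lem}
\begin{proof}
  Split $Z=(Z',Z'')$, with $Z''\in\co^2$ and $\rho_{Z''}$ invertible.
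  Let $(x,y)\in\mm_0$ be near $(p,\tilde p)$, and let $\varphi$ be a
  deformation of the identity germ at $x$. Near $(x,y)$, solve the
  condition $(\varphi(Z),W)\in\mm$ in the form $Z''=\Theta(Z',W)$.

  By (r1) and (r2), some $n$ of the functions
  $\partial_{Z'}^\alpha\Theta_j(x',W)$, including the two with
  $\alpha=0$, form a coordinate system $C(W)$ at $y$. One choice of
  indices, say with $|\alpha|\le\ell$, works for all nearby $(x,y)$.
  Let $C_0$ be the undeformed $C$, and set
  \[
    \psi=C^{-1}\circ C_0.
  \]
  This is a deformation of the identity germ at $y$. If
  $(\mm,\varphi)$ is replaced by
  $((H,\tilde H)\mm,H\circ\varphi)$, then $C$ becomes
  $C\circ\tilde H^{-1}$, so $\psi$ becomes $\tilde H\circ\psi$.

  For fixed $\mm$, the $j$-jet of $\psi$ at $y$ depends only on the
  $(j+\ell)$-jet of $\varphi$ at $x$. Indeed, the two components with
  $\alpha=0$ give $\Theta(x',\psi(y))=x''$. So the $(j+\ell)$-jet of
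  $\Theta$ at $(x',\psi(y))$ is unchanged if $\varphi$ is replaced by
  a map with the same $(j+\ell)$-jet at $x$. The $j$-jet of $C$ at
  $\psi(y)$ is then unchanged too. The same construction applies with
  the two factors exchanged.

  Next we choose chains of points. Among compositions of flows of
  fields tangent to the fibers, starting at $(p,\tilde p)$ and staying
  near it, take one whose rank as a function of the times is maximal.
  All these fields are tangent to its local image, so by (r3) it is a
  submersion at some value of the times. Follow it by the inverse
  flows with the times frozen at that value. This gives a submersion
  onto a neighborhood of $(p,\tilde p)$. A local section of its
  $Z$-component gives chains
  \[
    p=x_0,\ y_1,\ x_1,\ \ldots,\ y_m,\ x_m,\qquad
    (x_{j-1},y_j),\ (x_j,y_j)\in\mm_0\cap\Omega,
  \]
  depending holomorphically on the endpoint $x_m$, which ranges over a
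  neighborhood of $p$.

  Put $k=2m\ell$, and let $\varphi_0$ represent $\Lambda$. Applying
  the construction $2m$ times along a chain gives a germ $\varphi_m$
  at $x_m$. Define $\chi(\mm,\Lambda)(x_m)=\varphi_m(x_m)$. This value
  is independent of the representative $\varphi_0$, it is holomorphic
  in $x_m$ and the parameters, and it satisfies (\ref{equiv1}). In the
  undeformed case every germ along the chain is the identity.
\end{proof}

\subsection{A weighted blow-up}\label{blow}

Give the coordinates of $Z$ positive integer weights
$\mu_1=1,\mu_2,\ldots,\mu_n$, and give those of $W$ any positive
integer weights. Write $\delta_t$ for the corresponding dilations of
either factor, and $\ee=\sum\mu_jZ_j\partial/\partial Z_j$.

Let $\rho^0$ be a pair of weighted homogeneous polynomials, and assume
that the ``model'' $\mm_0=\{\rho^0=0\}$ has a regular point
$(p,\tilde p)$. The model may be singular at the origin. After moving
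the point slightly and applying a dilation, we may assume $p=(1,y^0)$.

Let $\cc$ be the class of germs at $0$ of complex submanifolds $\mm$
of codimension $2$ whose ideal has generators
$\rho_j=\rho^0_j+(\text{higher weight})$. The rescaled manifolds
$\mm_t=\delta_t^{-1}\mm$ then form a deformation of $\mm_0\cap\Omega$.
For a formal map $H$ of either factor, put
$H_t=\delta_t^{-1}\circ H\circ\delta_t$, and define the groups
\[
  U_K=\{H:\ H_t=\id+O(t^{K+1})\},\qquad K\ge0.
\]

Use $Z=\delta_t(1,y)$ to introduce coordinates $(t,y)$. Let $\grp$ be
the set of germs of maps
\[
  \delta_t(1,y)\mapsto\delta_t\big((1,y)+a(t,y)\big),
  \qquad a\in t\,\co\{t,y-y^0\}^n.
\]
We call $a$ the ``displacement'' of the map. In the coordinates
$(t,y)$, these are the biholomorphic germs at $(0,y^0)$ of the form
$(t+O(t^2),y+O(t))$, so $\grp$ is a group. Formal displacements give a
larger group, which contains $U_0$.

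Such a formal map belongs to $U_K$ exactly when each component $a_j$
contains only monomials
\begin{equation}\label{mono}
  t^d(y-y^0)^\alpha\quad\text{with}\quad d>K,\quad
  \sum_{i\ge2}\mu_i\alpha_i\le\mu_j+d.
\end{equation}
Indeed, this monomial contributes to $H_j$ the term
\[
  Z_1^{\mu_j+d-\sum\mu_i\alpha_i}\prod_{i\ge2}(Z_i-y^0_iZ_1^{\mu_i})^{\alpha_i}.
\]
The functions $Z_1$ and $Z_i-y_i^0Z_1^{\mu_i}$ are coordinates at the
origin. So the same formula shows that \emph{an element of $U_K$
converges near the origin if and only if its displacement converges}.

\subsection{A singular differential equation}

To apply Lemma \ref{chart} to $\mm_t$, we need an invariant choice of
jets $\Lambda(t)$. Fix an integer $K$, to be specified below. Let
$\eta_t$ be the Taylor polynomial of degree $K$ in $t$ of the pulled
back vector field $\chi(\mm_t,\Lambda_0)^*\ee$, so that $\eta_0=\ee$.
In the finite dimensional space of $k$-jets at $p$, consider the
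equation
\begin{equation}\label{ode}
  t\frac{d\Lambda}{dt}=F(t,\Lambda):=
  j^k_p\Big[\big(\chi(\mm_t,\Lambda)_*\eta_t-\ee\big)\circ\Lambda\Big].
\end{equation}
The function $F$ is holomorphic near $(0,\Lambda_0)$, and
$F(t,\Lambda_0)=O(t^{K+1})$ by the choice of $\eta_t$. The matrix
$A=F_\Lambda(0,\Lambda_0)$ depends on neither $\mm$ nor $K$. Choose
$K$ at least as large as every integer eigenvalue of $A$.

Equation (\ref{ode}) is of the classical Briot--Bouquet type. It has a
unique formal solution $\Lambda(t)=\Lambda_0+\xi(t)$ with
$\xi=O(t^{K+1})$, and this solution converges. To see this, write it
as
\[
  \xi=(t\partial_t-A)^{-1}\big(F(t,\Lambda_0+\xi)-A\xi\big).
\]
This determines the coefficients recursively. The matrices
$(d-A)^{-1}$, $d>K$, are uniformly bounded. So for small $\epsilon$
the right side is a contraction of a small ball in the norm
$\sum|\xi_d|\epsilon^d$.

Define $\Psi_\mm\in\grp$ by
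\[
  \Psi_\mm(\delta_t(1,y))=\delta_t\big(\chi(\mm_t,\Lambda(t))(1,y)\big).
\]
If $\mm$ is the model itself, then $\eta_t=\ee$ and
$\Lambda(t)=\Lambda_0$, so $\Psi_\mm=\id$.

Now let $\mm'=(H,\tilde H)\mm$, with $H,\tilde H\in U_K$ convergent.
The families $\mm_t$ and $\mm'_t=(H_t,\tilde H_t)\mm_t$ agree modulo
$t^{K+1}$, so they have the same $\eta_t$. We have
$t\partial_tH_t=DH_t\cdot\ee-\ee\circ H_t$. Hence
$\Lambda'=H_t\circ\Lambda$ satisfies
\[
  t\frac{d\Lambda'}{dt}=
  j^k_p\Big[\big((H_t\circ\chi(\mm_t,\Lambda))_*\eta_t-\ee\big)\circ\Lambda'\Big].
\]
By (\ref{equiv1}), this is Equation (\ref{ode}) for $\mm'$. Also
$\Lambda'=\Lambda_0+O(t^{K+1})$. Uniqueness, and (\ref{equiv1}) again,
give
\begin{equation}\label{equiv2}
  \Psi_{(H,\tilde H)\mm}=H\circ\Psi_\mm\qquad(H,\tilde H\in U_K).
\end{equation}

The construction uses only composition, differentiation, the implicit
function theorem at the undeformed data, and the recursion for $\xi$.
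So the coefficient of $t^d$ in the displacement of $\Psi_\mm$ is a
polynomial in the coefficients of those terms of $\rho_j$ whose weight
exceeds that of $\rho_j^0$ by at most $d$. In particular it is
determined by a finite jet of $\mm$, as is membership in $\cc$. By
truncation, $\Psi_\mm$ is therefore defined for formal $\mm$, and
(\ref{equiv2}) holds for formal maps and manifolds.

\begin{prop}\label{conv}
  Let $\mm\in\cc$, for a model with a regular point. If a pair of
  invertible formal maps $(H,\tilde H)$ takes $\mm$ to a convergent
  germ $\mm'$, then $H$ converges.
\end{prop}
\begin{proof}
  Compose $H$ and $\tilde H$ on the left with the inverses of their
  Taylor polynomials of high degree. This reduces the claim to the
  case $H,\tilde H\in U_K$ and $\mm'\in\cc$. By (\ref{equiv2}),
  $H=\Psi_{\mm'}\circ\Psi_\mm^{-1}$ has a convergent displacement. It
  converges by Subsection \ref{blow}.
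\end{proof}

\section{A convergent normal form}\label{nf}

Return to (\ref{M}), with the weights of Subsection \ref{de} on both
factors and $\rho^0=(w-q,\omega-q^*)$. Assume that this model has a
regular point, and write $\Psi_M$ for $\Psi_\mm$. Let $\Pi$ be the
projection of displacements that keeps the monomials (\ref{mono}) and
discards the others. The normalizing condition in high degrees is
\begin{equation}\label{cond}
  \Pi\big(\text{displacement of }\Psi_M^{-1}\big)=0.
\end{equation}
Achieving it is a nonlinear analogue of Birkhoff factorization.

\begin{lem}\label{birk}
  If $M$ is real analytic, then there is exactly one formal $H\in U_K$
  such that $H^{-1}(M)$ satisfies {\rm(\ref{cond})}, and it converges.
\end{lem}
\begin{proof}
  By (\ref{equiv2}), $\Psi_{H^{-1}(M)}^{-1}=\Psi_M^{-1}\circ H$. Let
  $a$ and $b$ be the displacements of $H$ and $\Psi_M^{-1}$. Write
  $\delta_t((1,y)+a)=\delta_{t'}(1,y')$, so that $t'=t(1+a_1)$. The
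  composite has displacement
  \[
    a+\delta_{1+a_1}b(t',y')=a+tB(t,y,a),
  \]
  where $B$ is holomorphic near $(0,y^0,0)$. So the requirements on
  $H$ are equivalent to
  \[
    a=-\Pi\big(tB(t,y,a)\big).
  \]
  The factor $t$ makes the formal solution unique.

  Consider the Banach algebra norm $\sum|c_{d\alpha}|\epsilon^dr^{|\alpha|}$
  on series $\sum c_{d\alpha}t^d(y-y^0)^\alpha$. The projection $\Pi$
  does not increase it. For a fixed small $r$, the map
  $a\mapsto B(t,y,a)$ is bounded and Lipschitz on a fixed small ball,
  uniformly for small $\epsilon$. Since $t$ has norm $\epsilon$, the
  right side is a contraction of that ball when $\epsilon$ is small.
  So $a$ converges, and so does $H$.
\end{proof}

We now express (\ref{cond}) in terms of the defining equation. For
$d>K+2$, the coefficient of $t^{d-2}$ in (\ref{cond}) can be regarded
as an element of $V_d$. It is a real polynomial in $e_3,\ldots,e_d$.
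Since $e_j$ enters $\mm_t$ only through $t^{j-2}e_j$, this polynomial
has weight $d-2$ when $e_j$ is given weight $j-2$. So it has the form
\[
  \lambda_d(e_d)+\sigma_d(e_3,\ldots,e_{d-1}),
\]
with $\lambda_d:\pp_d\to V_d$ real linear and $\sigma_d(0)=0$.

Apply this to the image of the quadric under $\id+v$, $v\in V_d$. For
this manifold $e_3=\cdots=e_{d-1}=0$ and $e_d=L_dv$, while
$\Psi_M=\id+v$ by (\ref{equiv2}). It follows that
\begin{equation}\label{left}
  \lambda_dL_dv=-v.
\end{equation}
Thus $L_d$ is injective, and $\nn_d=\ker\lambda_d$ is a complement to
its image. With $\Phi_d=L_d\sigma_d$, condition (\ref{cond}) becomes
\begin{equation}\label{normal}
  e_d-\Phi_d(e_3,\ldots,e_{d-1})\in\nn_d
\end{equation}
for all $d>K+2$. For $3\le d\le K+2$, put $\Phi_d=0$ and let $\nn_d$
be any real complement to the image of $L_d$. We say that $M$ is in
``normal form'' if (\ref{normal}) holds for all $d\ge3$.

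\begin{prop}\label{nfprop}
  If the complexified quadric has a regular point, then $q$ has finite
  dimensional isotropy. The formal transformations taking a given $M$
  to normal form are parametrized by $G^0\times\prod_{d\ge3}\ker L_d$.
  If $M$ is real analytic, they all converge.
\end{prop}
\begin{proof}
  The first claim follows from (\ref{left}). In (\ref{factor}), $H^0$
  may be chosen freely. Once $v_3,\ldots,v_{d-1}$ are chosen, the
  $v_d$ that achieve (\ref{normal}) form a coset of $\ker L_d$. This
  gives the parametrization.

  Write a normalizing transformation as $H''\circ H'$, with $H'$
  polynomial and $H''\in U_K$. Then $H'(M)$ is real analytic and its
  image under $H''$ satisfies (\ref{cond}). So $H''$ converges by
  Lemma \ref{birk}.
\end{proof}

\section{Quadrics with a regular point}\label{quadrics}

\subsection{An isotropy criterion}\label{crit}

We show that a quadric whose complexification has no regular point has
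infinitesimal automorphisms of arbitrarily high weight. The analogous
question at CR points is studied in \cite{ber1}; here the vector
fields must be holomorphic at the CR singular point.

The complexified quadric has coordinates $(z,\zeta)$. Its two families
of fibers are those of $\pi=(z,q)$ and $\pi^*=(\zeta,q^*)$. If a
nonconstant weighted homogeneous polynomial $a(Z)$ is real valued on
the quadric, then all the fields $a^j\ee$ are annihilated by
(\ref{L}). In particular, with $a=w$, a flat $q$ never has finite
dimensional isotropy. We separate cases by the rank of $(R|\bar P)$,
as in \cite{lnr}.

Case (1). Suppose $\rank(R|\bar P)\le1$ and $q$ is not flat. After a
linear change and the removal of holomorphic terms,
$q=\zeta_1(z_2+c\zeta_1)$, one of the Levi-flat quadrics of \cite{gl}.
If $c=0$, every polynomial multiple of
$z_2\partial_{z_2}+w\partial_w$ is annihilated by (\ref{L}). If
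$c\ne0$, divide $(z_2+2c\zeta_1)\zeta_1^j$ by $q-w$ as polynomials in
$\zeta_1$, and write the remainder as $g(Z)-\zeta_1f_2(Z)$. Then
$(z_1^j,f_2,0,\ldots,0,g)$ is annihilated by (\ref{L}) for every $j$.

In the remaining cases $\rank(R|\bar P)\ge2$, so (r1) holds
generically. The generic fiber $\{\zeta:q(z,\zeta)=w\}$ is
irreducible. Otherwise $q(z,\cdot)$ would be a quadratic polynomial in
a single linear form for generic $z$, which forces
$\rank(R|\bar P)=1$. The vectors $v=(f,g)$ in (r2) are therefore the
solutions of the identities in $\zeta$
\begin{equation}\label{degen}
  g-q_z\cdot f=c_1(q-w),\qquad q^*_z\cdot f=c_2(q-w),
\end{equation}
where $c_1,c_2$ are constants. This is a linear system for
$(f,g,c_1,c_2)$, with coefficients polynomial in $Z$.

Case (2). Suppose (\ref{degen}) has a nonzero solution for generic
$Z$. Then it has a polynomial solution with $(f,g)\ne0$. On the
quadric, $g-q_z\cdot f$ vanishes, and so does $q_\zeta\cdot\bar f$,
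which is the conjugate of $q^*_z\cdot f$. So all polynomial multiples
of $(f,g)$, and their homogeneous parts, are annihilated by (\ref{L}).

Case (3). Otherwise (r2) holds generically, its second half following
by conjugation. So if there is no regular point, (r3) fails
generically. Let $G_1$ and $G_2$ be the identity components of the
groups of linear maps of $\co^{2n-2}$ preserving $\pi$ and $\pi^*$,
respectively. They generate a connected algebraic group $G$, whose Lie
algebra is generated by theirs (\cite{borel} \S\S2.2, 7.6, 7.7). Since
(r3) fails, $G$ has no open orbit. By Rosenlicht's theorem that
rational invariants separate generic orbits (\cite{ros}), $G$ has a
nonconstant rational invariant $I$.

The Lie algebra of $G_1$ contains the linear vector fields
$q_{\zeta_j}\partial_{\zeta_l}-q_{\zeta_l}\partial_{\zeta_j}$. So $I$
is constant on the generic fibers of $\pi$. These are irreducible, so
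$I=(a/b)\circ\pi$ for coprime polynomials $a,b$.

The fibers of $\pi$ have dimension at most $n-2$, except over
$\{Rz=0\}$ when $P=0$; in that case $\rank R\ge2$. So $\pi$ maps no
hypersurface into a set of codimension $2$, and $a\circ\pi$,
$b\circ\pi$ are still coprime. The same reasoning applies to $\pi^*$.
Hence the numerator and denominator of $I$ are polynomials in $\pi$,
and also polynomials in $\pi^*$.

A nonconstant homogeneous part $J$ of one of them has the same
property, and so does $J^*$. One of $J+J^*$, $i(J-J^*)$ is nonzero. It
is the restriction of a weighted homogeneous polynomial in $Z$, and it
is real valued on the quadric. As noted above, this gives the required
vector fields.

Together with Proposition \ref{nfprop}, these cases prove:

\begin{prop}\label{iff}
  The complexified quadric has a regular point if and only if $q$ has
  finite dimensional isotropy. \qed
\end{prop}

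\begin{cor}\label{explicit}
  If $\det R\ne0$, then $q$ has finite dimensional isotropy if and
  only if it is not flat. If $n=3$, then $q$ has finite dimensional
  isotropy if and only if it is neither flat nor equivalent to one of
  {\rm(\ref{three})}.
\end{cor}
\begin{proof}
  The first two polynomials in (\ref{three}) belong to Case (1). On
  the third quadric, $z_1(w-z_1z_2)=|z_1|^2(z_2+\z_2)$ is real. This
  proves necessity.

  Conversely, let $q$ be as stated. If $n=3$ and $\det R=0$, then
  \cite{coffman} Theorem 7.1 allows us to take $R=\mat0100$, and shows
  that $\rank(R|\bar P)=1$ only for the first two polynomials in
  (\ref{three}). So in all cases $\rank(R|\bar P)\ge2$.

  If $P\ne0$, then (\ref{degen}) gives $c_1=c_2=0$ and
  $Rf=\bar R^Tf=0$. If $P=0$, then $R$ is invertible, and for $w\ne0$
  the second identity gives $c_2=0$ and $\bar R^Tf=0$. Either way
  $f=0$, and then $g=0$. So (r2) holds generically. By Proposition
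  \ref{FH} the quadric has a minimal CR point. For real analytic
  manifolds minimality is the bracket condition, so (r3) also holds
  generically.
\end{proof}

\subsection{Generic quadratic parts}

\begin{prop}\label{generic}
  For $(R,P)$ outside a countable union of proper real algebraic
  subsets, $L_d$ is injective for every $d\ge3$.
\end{prop}
\begin{proof}
  Failure of injectivity is an algebraic condition for each $d$, so
  one example is enough. Take $P=0$, with $R$ invertible and not a
  multiple of a Hermitian matrix. Then $q$ and $q^*$ are irreducible
  and not proportional. The equation $L_d(f,g)=0$ and its conjugate
  are
  \[
    g=\zeta^TRf+\bar f^TRz,\qquad
    \bar g=\zeta^T\bar R^Tf+\bar f^T\bar R^Tz,
  \]
  with $w=q$ and $\omega=q^*$. Write $f=\sum f_l(z)w^{(d-1-l)/2}$,
  where $f_l$ has degree $l$. Sort the terms by
  $\nu=\deg_z-\deg_\zeta$.

  For $\nu\ge2$, the second equation gives $f_l=0$ for $l\ge3$.

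  For $\nu=1$, let $d=2j+3$. The equations read
  \[
    g_1(z)q^{j+1}=(\zeta^TRf_2)q^j+(\bar f_0^TRz)(q^*)^{j+1},\quad
    0=(\zeta^T\bar R^Tf_2)q^j+(\bar f_0^T\bar R^Tz)(q^*)^{j+1},
  \]
  with $g_1$ linear. If $j=0$, the second gives
  $f_2=-(\bar f_0^T\bar R^Tz)z$, so $q$ divides $\zeta^TRf_2$. For
  every $j$, the first now shows that $q$ divides $\bar f_0^TRz$. So
  $f_0=0$, and then $f_2=0$.

  For $\nu=0$, let $d=2j+2$, $j\ge1$. The first equation reads
  $cq^{j+1}=(\zeta^TRf_1)q^j+(\bar f_1^TRz)(q^*)^j$, with $c$
  constant. So $q$ divides $\bar f_1^TRz$, which means $f_1=\alpha z$
  for a scalar $\alpha$. Then $(c-\alpha)q^j=\bar\alpha(q^*)^j$, so
  $\alpha=0$. Thus $f=0$ and $g=0$.
\end{proof}

\section{Quadratically flat points of finite type}\label{flat}

Suppose $q$ is real valued, $\det R\ne0$, $\det\Gamma\ne0$, and $M$
has finite type. The quadric has no regular point, but we will find
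other weights for which $\mm$ has a model that does.

\subsection{A preliminary reduction}

Write $h=\alpha+i\beta$, with $\alpha=q+O(3)$ and $\beta$ real.
Suppose that
\[
  \beta=\gamma\alpha+\phi+O(\mu+1),
\]
where $\gamma$ is a real polynomial vanishing at $0$ and $\phi$ is
homogeneous of degree $\mu$. This holds for $\mu=3$, $\gamma=0$. If
$\phi=\ip g(z)+\gamma'q$ for homogeneous polynomials $g$, $\gamma'$,
then replacing $w$ by $w-g$ and $\gamma$ by $\gamma+\gamma'$ increases
$\mu$. If this could be repeated forever, we would get
$h-g=(1+i\gamma)\rp(h-g)$ for formal series $g$ and $\gamma$, contrary
to finite type.

So we may assume that $\phi$ is not of that form. Since $\phi$ is
real, this says:
\begin{equation}\label{nph}
  \phi\ne a(z)+b(\zeta)\ \text{ on the cone } X=\{q(z,\zeta)=0\},
\end{equation}
for all polynomials $a,b$. The quadratic form $q$ is nondegenerate,
because $\det\Gamma\ne0$, so $X$ is irreducible. With
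$u=(w+\omega)/2$, the equations of $\mm$ are
\begin{equation}\label{two}
  \alpha(z,\zeta)=u,\qquad
  \frac{w-\omega}{2i}=\gamma u+\phi+O(\mu+1),
\end{equation}
where the last term depends only on $(z,\zeta)$.

The following observation will be used to check (r3).

\begin{lem}\label{ext}
  Let $Y$ be an irreducible weighted homogeneous variety with two
  dilation invariant fibrations that generically satisfy {\rm(r3)}.
  Let $r$ be a rational function on $Y$ of weight $\kappa>0$. Lift the
  fibers to $Y\times\co$ by keeping the new coordinate $x$ constant
  for the first family, and $r-x$ constant for the second. If
  {\rm(r3)} fails generically on $Y\times\co$, then $r=a+b$, where $a$
  and $b$ are rational of weight $\kappa$ and locally constant on the
  first and second families of fibers, respectively.
\end{lem}
\begin{proof}
  The brackets span an integrable distribution that projects
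  isomorphically onto $TY$ at generic points. It is invariant under
  translations of $x$, and under dilations with $x$ of weight
  $\kappa$. So it is given by $dx=\theta$, where $\theta$ is a closed
  rational $1$-form on $Y$ of weight $\kappa$. Let $a$ be $1/\kappa$
  times the contraction of $\theta$ with the generator of the
  dilations. Cartan's formula gives $\theta=da$. Take $b=r-a$.
\end{proof}

\subsection{The case $P\ne0$ or $n\ge4$}

Give $z,\zeta$ weight $1$, and give $w,\omega$ weight $\mu\ge3$. The
model of (\ref{two}) is
\[
  q=0,\qquad w-\omega=2i\phi.
\]
It satisfies (r1) generically.

The generic fiber $\{\zeta:q(z,\zeta)=0\}$ of $X$ is a hyperplane if
$P=0$. If $P\ne0$, it is an irreducible quadric. Otherwise $q$ would
have rank at most $2$ on $V\oplus\co z$, where $V=\{z=0\}$. The
$q$-orthogonal complement $V^\perp\cap z^\perp$ would then be
isotropic for generic $z$. These hyperplanes cover a dense subset of
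$V^\perp$, so $V^\perp$ would be isotropic. Then $V=V^\perp$, and
$P=0$.

A vector $(f,g)$ as in (r2) satisfies $q_z\cdot f=0$ and
$g=2i\phi_z\cdot f$ on such a fiber. If $P\ne0$, the fiber lies in no
hyperplane, so $Rf=0$ and $(f,g)=0$. If $P=0$, then $f$ is a multiple
of $z$. A nonzero solution would make $z\cdot\phi_z$ constant on the
fiber. If this happened for generic $z$, every bihomogeneous part of
$\phi$ of positive degree in both $z$ and $\zeta$ would vanish on $X$,
contrary to (\ref{nph}). So (r2) holds generically.

The two families of fibers of $X$ span a hyperplane in $TX$. Their
bracket modulo this hyperplane is the pairing defined by $R$ between
$\ker q_z$ and $\ker q_\zeta$. It is nonzero if $n\ge4$. If $n=3$, it
vanishes only where
\[
  q_z^TR^{-1}q_\zeta=\zeta^TRz+z^TPz+\zeta^T\bar P\zeta+z^TPR^{-1}\bar P\zeta
\]
vanishes. If this form were a multiple of $q$, with $P\ne0$, it would
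equal $2q$. That gives $\bar R=PR^{-1}\bar P$, and so $\det\Gamma=0$.
Hence $X$ satisfies (r3) generically.

Suppose (r3) fails generically for the model. Lemma \ref{ext}, with
$x=w$, gives $2i\phi=a(z)+b(\zeta)$ on $X$, where $a$ and $b$ are
rational and homogeneous of degree $\mu$. We show that they are
polynomials, which contradicts (\ref{nph}).

If $P=0$, then $z$ and $\zeta$ can be scaled separately on $X$, and
comparing bidegrees gives $a=2i\phi(z,0)$, $b=2i\phi(0,\zeta)$. If
$P\ne0$, all fibers of $X$ have dimension $n-2$. So the reduced
denominators $a_1(z)$ and $b_1(\zeta)$ have the same zero set on $X$,
namely the common polar set of $a$ and $b$. If that set is nonempty,
then $a_1(0)=0$. Choose $\zeta\ne0$ with $\zeta^T\bar P\zeta=0$. Then
$(0,\lambda\zeta)\in X$, so $b_1(\lambda\zeta)=0$ for all $\lambda$.
For generic $z$, the equation $q(z,\lambda\zeta)=0$ has a solution
$\lambda$, since $\zeta^TR\ne0$. So $a_1(z)=0$ for generic $z$, which
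is impossible.

\subsection{The case $P=0$, $n=3$}

Here $X$ fails (r3), and a third weight is needed. By (\ref{nph}),
some bihomogeneous part of $\phi$, of positive degree in both $z$ and
$\zeta$, is nonzero at a point of $X$. Make independent linear changes
of $z$ and $\zeta$ so that this point is $z=\zeta=(1,0)^T$ and
$q=z_1\zeta_2+z_2\zeta_1$. The restriction $\phi_0(z_1,\zeta_1)$ of
$\phi$ to the plane $z_2=\zeta_2=0$ then satisfies
$\partial_{z_1}\partial_{\zeta_1}\phi_0\not\equiv0$.

Let $m\ge3$ be the order of $\alpha$ on that plane, and let
$\alpha_m(z_1,\zeta_1)$ be the part of degree $m$ of its restriction.
If $m<\mu$ and
\begin{equation}\label{remov}
  \alpha_m=cz_1^{m-1}\zeta_1+c'z_1\zeta_1^{m-1},
\end{equation}
then the new coordinates $z_2+cz_1^{m-1}$ and
$\zeta_2+c'\zeta_1^{m-1}$ increase the order, without changing $q$ or
$\phi$. After finitely many steps, one of two things holds. Either
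$m<\mu$ and (\ref{remov}) fails, and we put $\varepsilon=0$; or the
order is at least $\mu$, and we put $m=\mu$, $\varepsilon=1$.

Use the weights $(1,m-1,\mu)$ on each factor. The model of (\ref{two})
is
\[
  z_1\zeta_2+z_2\zeta_1+\alpha_m=\varepsilon u,\qquad w-\omega=2i\phi_0.
\]
Condition (r1) holds where $z_1\zeta_1\ne0$. A generic $Z$-fiber is
parametrized by $\zeta_1$. For a vector as in (r2), the relation
$g=2if_1\partial_{z_1}\phi_0$ along the fiber forces $f_1=g=0$, and
then $f_2=0$. The other half of (r2) is the same.

Apply Lemma \ref{ext} to the hypersurface $Y=\{w-\omega=2i\phi_0\}$ in
$(z_1,w,\zeta_1,\omega)$-space. It has coordinates $(z_1,\zeta_1,u)$,
and satisfies (r3) where $\partial_{z_1}\partial_{\zeta_1}\phi_0\ne0$.
Take $x=z_2/z_1$ and $r-x=\zeta_2/\zeta_1$. If (r3) fails generically
for the model, then
\[
  r=\frac{\varepsilon u-\alpha_m}{z_1\zeta_1}=a(z_1,w)+b(\zeta_1,\omega)
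\]
on $Y$, where $a$ and $b$ have weight $m-2<\mu$.

Differentiating twice in $u$ gives $a_{ww}=-b_{\omega\omega}$. This
function is constant on both families of fibers, so it is constant. It
has negative weight, so it is zero. Differentiating once now gives
$a_w(z_1)+b_\omega(\zeta_1)=\varepsilon/(z_1\zeta_1)$. This forces
$\varepsilon=0$, and then $a_w=b_\omega=0$ for the same reason as
before. But then $\alpha_m$ has the form (\ref{remov}), which was
excluded.

So in every case there are coordinates on the two factors in which
$\mm$ has a model with a regular point. Proposition \ref{conv} gives:

\begin{prop}\label{flatconv}
  If $q$ is flat, $\det R\ne0$, $\det\Gamma\ne0$, and $M$ is real
  analytic of finite type, then every formal equivalence from $M$ to a
  real analytic germ converges. \qed
\end{prop}

\section{A divergent example}\label{ex}

Kossovskiy and Shafikov \cite{ks} used differential equations with
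irregular singularities to construct nonminimal hypersurfaces that are
formally but not holomorphically equivalent. We use that idea here,
with Euler's equation.

\begin{example}\label{counter}
  Put $s=|z_2|^2$. Define fourfolds $M$ and $M'$ in $\co^3$ by
  $w=u/(1-ius)$, where the real analytic, real valued function
  $u(z,\z)$ is given by
  \begin{align*}
    M:&\quad 2\rp(z_1\z_2e^{is})=u,\\
    M':&\quad 2\rp(z_1\z_2e^{is})=
      u-s\int_{-s}^s\frac{ue^{i\sigma}}{1-iu\sigma}\,d\sigma.
  \end{align*}
  Both have $q=z_1\z_2+z_2\z_1$, so they are nondegenerate and in
  general position. Both have infinite type.

  The divergent series $y(w)=\sum_{j\ge0}(-1)^jj!\,w^{j+1}$ satisfies
  $w^2y'+y=w$. For $w_\sigma=u/(1-iu\sigma)$ we have
  $\partial_\sigma w_\sigma=iw_\sigma^2$, and hence
  \[
    \partial_\sigma\big(iy(w_\sigma)e^{i\sigma}\big)=-w_\sigma e^{i\sigma}.
  \]
  Also $w_s=w$ and $w_{-s}=\bar w$. Integrating from $-s$ to $s$ shows
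  that
  \[
    H(z_1,z_2,w)=(z_1+iz_2y(w),\,z_2,\,w)
  \]
  is a formal equivalence $M\to M'$. By the next Lemma, every formal
  equivalence $M\to M'$ is the composite of $H$ and a rotation, so it
  diverges.
\end{example}

\begin{lem}
  The only formal automorphisms of this $M$ are
  $(z,w)\mapsto(cz,w)$, $|c|=1$.
\end{lem}
\begin{proof}
  In the complexification, $s=z_2\zeta_2$,
  $u=z_1\zeta_2e^{is}+z_2\zeta_1e^{-is}$, and $1/\omega-1/w=2is$. Let
  $(F_1,F_2,G)$ be a formal automorphism. Unbarred series are
  evaluated at $(z,w)$, and barred ones at $(\zeta,\omega)$. Put
  \begin{equation}\label{uprime}
    s'=F_2\bar F_2,\qquad u'=F_1\bar F_2e^{is'}+F_2\bar F_1e^{-is'},
  \end{equation}
  so that $G=u'/(1-iu's')$. We will use the fact that $e^{\kappa s}$,
  $\kappa\ne0$, is not the quotient of a series in $z_2$ by a series
  in $\zeta_2$.

  Setting $\zeta=0$ gives $G(z,0)=0$. So $G$ is $w$ times a unit, and
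  we can write $1/G=a(z)/w-2i\beta(z,w)$. Multiply
  $1/\bar G-1/G=2is'$ by $u$ and set $\zeta=0$. This shows that $a$ is
  a nonzero real constant, and the identity becomes
  \begin{equation}\label{star}
    F_2\bar F_2=as+\beta+\bar\beta.
  \end{equation}
  At $z_1=\zeta_1=0$, its mixed terms give $F_2(0,z_2,0)=cz_2$, with
  $|c|^2=a$.

  Step (1). We show that $F_2$ and $\beta$ do not involve $z_1$.
  Otherwise, among the monomials $w^kz_1^j$, $j\ge1$, that occur in
  either series, take the one with $k$ least and then $j$ least. Let
  $f(z_2)$ and $b(z_2)$ be its coefficients in $F_2$ and $\beta$.
  Substitute $z_1=(x+v)z_2e^{-is}$ and $\zeta_1=-x\zeta_2e^{is}$, so
  that $u=vs$. The coefficient of $x^jv^k$ in (\ref{star}), divided by
  $s^k$, gives
  \[
    z_2^je^{-ijs}(\bar c\zeta_2f-b)+(-\zeta_2)^je^{ijs}(cz_2\bar f-\bar b)=0.
  \]
  Setting $\zeta_2=0$ gives $b=0$. The fact above then gives $f=0$, a
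  contradiction.

  Step (2). Now $s'$ and $u'$ are series in $z_2,\zeta_2,u$. So they
  are annihilated by the vector field
  $z_2e^{-is}\partial_{z_1}-\zeta_2e^{is}\partial_{\zeta_1}$. Apply it
  to (\ref{uprime}), and write $D$ for the unit
  $\partial F_1/\partial z_1$:
  \begin{equation}\label{starstar}
    z_2\bar F_2De^{i(s'-s)}=\zeta_2F_2\bar De^{-i(s'-s)}.
  \end{equation}
  Setting $z_2=0$ shows that $F_2=z_2\varphi(z_2,w)$.

  In (\ref{star}), the variables $z_2,\zeta_2,u$ are independent.
  Setting $\zeta_2=0$, so that $w=\omega=u$, shows that $\beta$
  depends only on $w$ and that $\bar\beta=-\beta$. Since
  $w-\omega=2isw\omega$, Equation (\ref{star}) becomes
  \[
    \varphi(z_2,w)\bar\varphi(\zeta_2,\omega)
    =a+2iw\omega\,\frac{\beta(w)-\beta(\omega)}{w-\omega}.
  \]
  Setting $\zeta_2=0$ again shows that $\varphi$ depends only on $w$.
  The equation is now an identity in the independent variables
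  $w,\omega$. At $\omega=0$ it gives $\varphi=c$, and then $\beta$ is
  constant. So $s'=as$, $G=w/(a+b_0w)$, and $u'=u/(a+b_0u)$, for a
  real constant $b_0$.

  Step (3). Equation (\ref{starstar}) now reads
  $\bar cDe^{i(a-1)s}=c\bar De^{-i(a-1)s}$. At $\zeta_2=0$ it is
  \[
    \bar cD(z_1,z_2,z_2\zeta_1)=c\bar D(\zeta_1,0,z_2\zeta_1).
  \]
  So $D$ does not involve $z_1$. Then $\bar D$ does not involve
  $\zeta_1$, and so $D$ does not involve $z_2$. Setting $u=0$ gives
  $a=1$, and it follows that $\lambda=\bar cD$ is a real constant.

  Write $F_1=c(\lambda z_1+f(z_2,w))$. Then (\ref{uprime}) becomes
  \[
    \lambda u+\zeta_2fe^{is}+z_2\bar fe^{-is}=u/(1+b_0u),
  \]
  an identity in $z_2,\zeta_2,u$. At $z_2=\zeta_2=0$ it gives
  $\lambda=1$ and $b_0=0$. Finally, the fact about $e^{\kappa s}$,
  applied to the coefficient of the lowest power of $w$ in $f$, gives
  $f=0$.
\end{proof}

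\section{Summary}\label{sum}

Lemma \ref{div} and Propositions \ref{conv}, \ref{nfprop}, and
\ref{iff} give the main result. Its last paragraph is Corollary
\ref{explicit}.

\begin{thm}\label{main}
  Let $n\ge3$, and let $q=\z^TRz+\rp(z^TPz)$ be arbitrary. The
  following are equivalent.
  \begin{itemize}
    \item[(I)] $q$ has finite dimensional isotropy.
    \item[(II)] Every formal equivalence between real analytic germs
      $w=q+O(3)$ in $\co^n$ converges.
  \end{itemize}
  When they hold, there are real subspaces $\nn_d$ with
  $\pp_d=L_d(V_d)\oplus\nn_d$, and real polynomial maps $\Phi_d$,
  depending only on $q$, such that every real analytic germ $w=q+O(3)$
  is biholomorphic to one of the form
  \[
    w=q+\sum_{d\ge3}e_d,\qquad e_d-\Phi_d(e_3,\ldots,e_{d-1})\in\nn_d.
  \]
  The formal transformations to this normal form are parametrized by
  the finite dimensional set $G^0\times\prod_{d\ge3}\ker L_d$, and all
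  of them converge. Two such germs are biholomorphic if and only if
  they have a normal form in common.

  If $\det R\ne0$, then {\rm(I)} holds exactly when $q$ is not flat.
  If $n=3$, then {\rm(I)} holds exactly when $q$ is neither flat nor
  equivalent to one of the three polynomials {\rm(\ref{three})}. \qed
\end{thm}

By Proposition \ref{generic}, for almost every $q$ the only remaining
freedom is the stabilizer $G^0$ of the quadratic normal form. For such
$q$ and $n=3$, counting monomials gives
\[
  \dim_{\mathbb R}\nn_d=2\binom{d+3}{3}
  -4\left\lfloor\frac{(d+1)^2}{4}\right\rfloor
  -2\left\lfloor\frac{(d+2)^2}{4}\right\rfloor.
\]
So Coffman's five quadratic moduli are followed by $12$ cubic, $28$
quartic, and $52$ quintic real coefficients, taken modulo $G^0$.

Adding Proposition \ref{flatconv} and Example \ref{counter} gives a
statement that includes the flat points.

\begin{thm}\label{second}
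  Let $M\subseteq\co^n$, $n\ge3$, be real analytic of real codimension
  $2$, with a nondegenerate CR singular point in general position. If
  $M$ has finite type, then every formal equivalence from $M$ to a
  real analytic germ converges. There are two such fourfolds in
  $\co^3$, of infinite type, that are formally but not
  biholomorphically equivalent. \qed
\end{thm}

Table 1 lists the outcome for the pairs $(R,P)$ in Coffman's
classification. ``Divergent'' means that the quadric itself has a
divergent formal automorphism.

\begin{center}
  Table 1\par\smallskip
  \renewcommand{\arraystretch}{1.6}
  \begin{tabular}{|c|c|l|}\hline
    $R$&$P$&\\ \hline
    $\mat100{e^{i\theta}}$, $0<\theta<\pi$&any&convergent normal form\\ \hline
    $\mat01{\tau}0$, $0<\tau<1$&any&convergent normal form\\ \hline
    $\mat011i$&any&convergent normal form\\ \hline
    $\mat0100$&$0$, $\mat1000$, $\mat0110$&divergent\\ \hline
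    $\mat0100$&all other normal forms&convergent normal form\\ \hline
    $\mat100{\pm1}$, $\mat0110$&any&divergent; see Theorem \ref{second}\\ \hline
    $\mat1000$, $0$&any&divergent\\ \hline
  \end{tabular}
\end{center}

\begin{rem}
  The maps $\Phi_d$ are given by the recursive construction above, not
  by a closed formula. Since $K$ may be increased, they can be taken
  to be zero up to any prescribed degree. Setting all of them to zero
  gives a formal normal form with linear conditions. By (II) it is
  still a complete biholomorphic invariant, up to the same finite
  dimensional freedom, but we do not know whether it converges. We
  have not classified the germs of infinite type, or the other germs
  that fall outside both theorems.
\end{rem}

\end{document}
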